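\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{nothing}[theorem]{}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{nothing*}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\Integ}{\mathbb{Z}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ztwo}{\mathbb{Z}_{(2)}}
\newcommand{\mgoth}{\mathfrak{m}}
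\newcommand{\agoth}{\mathfrak{a}}
\newcommand{\Pscr}{\mathscr{P}}
\newcommand{\Oscr}{\mathscr{O}}
\newcommand{\Lscr}{\mathscr{L}}
\newcommand{\Tscr}{\mathscr{T}}
\newcommand{\Nscr}{\mathscr{N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\vd}{vd}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Singularities of non-rigid varieties]{Hypersurface singularities\\ of non-rigid affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An affine variety over an algebraically closed field of characteristic $0$ is \emph{rigid} if its coordinate ring has no nonzero locally nilpotent derivation. We determine which isolated hypersurface singularities can occur on a non-rigid affine variety of dimension at least $2$: they are exactly those of the form $uv=g(z_1,\dots,z_r)$. In particular, one isolated hypersurface singularity of multiplicity at least $3$ forces an affine variety to be rigid. No grading and no global hypothesis is needed. This extends to all dimensions the hypersurface case of a theorem of Miyanishi on surfaces. The obstruction also applies to complete intersection singularities. Its proof is a parity argument in the equivariant Chow groups of spaces of Laurent polynomials. The rigidity conjecture for Pham-Brieskorn rings is a special case, and we give further applications to kernels of derivations and to cylinders.
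\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\bk$ is an algebraically closed field of characteristic $0$, and varieties are irreducible and reduced. A ring is \emph{rigid} if zero is its only locally nilpotent derivation. An affine variety is \emph{rigid} if its coordinate ring is, or equivalently, if it has no nontrivial $\Ga$-action. A \emph{cylinder} in a variety is a nonempty open subset of the form $U\times\aff^1$. A cylinder in $\Spec B$ or $\Proj B$ is \emph{basic} if it is the non-vanishing locus of one element of $B$ (homogeneous of positive degree in the second case).

Rigidity is a global property, but it can be forced by a single singular point. Two results of this kind are classical.

\begin{nothing}[Miyanishi \cite{Miy}] \label{miy}
Every singular point of a non-rigid normal affine surface is a cyclic quotient singularity.
\end{nothing}

\begin{nothing}[Flenner and Zaidenberg {\cite[Cor.\ 1.13]{FZ}}] \label{fz}
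Every isolated Cohen-Macaulay singular point of a non-rigid affine variety is a rational singularity.
\end{nothing}

By \ref{miy}, the only isolated hypersurface singularities on a non-rigid surface are the points $uv=z^r$. In higher dimensions \ref{fz} leaves much more room, since the cone over a smooth hypersurface of given degree has a rational singularity as soon as its dimension is large. The standard test case is the Pham-Brieskorn ring
$$
B_{a_1,\dots,a_n}=\bk[x_1,\dots,x_n]/(x_1^{a_1}+\cdots+x_n^{a_n}), \qquad n\ge3 .
$$
Following Daigle \cite{Dai}, write $\Pscr(n)$ for the statement that this ring is rigid whenever all $a_i\ge2$ and at most one $a_i$ equals $2$. It is conjectured that $\Pscr(n)$ always holds (\cite{KZ}, \cite{FZ}, \cite[1.22]{CPPZ}). The case $n=3$ is in \cite{KZ}. The case $n=4$ was completed by Chitayat and Dubouloz \cite{ChDu}, after Cheltsov, Park and Won \cite{CPW} had settled the cones over smooth cubic surfaces. For $n\ge5$ only special cases are in the literature; see the survey \cite[\S10]{Chi}. In particular, the description in \cite[\S8]{Dai} of the non-rigid Veronese subrings of $B_{a_1,\dots,a_n}$ is conditional.

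We show that the symmetry of these equations, and even their homogeneity, plays no role. What matters is the quadratic part of an equation at one point.

\begin{definition} \label{thick}
A closed point $P$ of a variety $X$ is \emph{thick} if
$$
\widehat\Oscr_{X,P}\cong\bk[[x_1,\dots,x_n]]/(F_1,\dots,F_c),
$$
where $c\ge1$, $F_1,\dots,F_c$ is a regular sequence of power series of order at least $2$, and the quadratic part of $F_1$ has rank at most $1$.
\end{definition}

\begin{theorem} \label{main}
Let $P$ be a thick point of a non-rigid affine variety $X$. Then $P$ lies in the image of a nonconstant morphism $\aff^1\to\Sing X$. In particular, an affine variety with an isolated singular point that is thick is rigid.
\end{theorem}

Nothing is assumed about $X$ away from $P$: it need not be normal or a complete intersection. The curve in the conclusion cannot be avoided, since $X'\times\aff^1$ is non-rigid for every affine variety $X'$. Here are the main consequences, in simplified form.

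\medskip
\noindent{\bf(1) Thm \ref{classif} (Classification).}
{\it An isolated hypersurface singularity of dimension at least $2$ occurs on some non-rigid affine variety if and only if it has the form $uv=g(z_1,\dots,z_r)$.}

\noindent For instance, the isolated compound Du Val points that occur on non-rigid affine threefolds are those of type $cA$.

\smallskip
\noindent{\bf(2) Cor.\ \ref{kernel}.}
{\it A polynomial in at least three variables that has an isolated critical point with Hessian of rank at most $1$ is annihilated by no nonzero locally nilpotent derivation.}

\smallskip
\noindent{\bf(3) Cor.\ \ref{nocyl}.}
{\it A locally factorial affine variety with an isolated thick point contains no cylinder, basic or not.}

\smallskip
\noindent{\bf(4) Corollaries \ref{weighted} and \ref{PB}.}
{\it A weighted homogeneous hypersurface of degree $d$ with an isolated singular point is non-rigid if and only if $d$ is the sum of the weights of two distinct variables. In particular, $\Pscr(n)$ holds for all $n\ge3$.}

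\smallskip
\noindent{\bf(5) Cor.\ \ref{projective}.}
{\it A smooth projective hypersurface of dimension and degree at least $3$ contains no cylinder.}

\noindent This includes the rational cubic fourfolds. According to \cite{Vir}, no smooth rational Fano variety of Picard rank one without a cylinder was known.

\section*{The method}

A $\Ga$-action gives a family of polynomial curves in $X$, singled out by their growth at infinity, with exactly one member through a general point. We express the number of members as an intersection number in a space of Laurent polynomials $\gamma(t)$, on which $\Gm$ acts by rescaling $t$. Then we move the general point to $P$. On curves with $\gamma(0)=P$, the coefficient of $t^2$ in $F_1(\gamma)$ is a square, and so the intersection number becomes twice another one. That other number is a priori only rational, because curves that are even functions of $t$ have nontrivial stabilizers. The heart of the proof is to show that its denominator is odd. We do this by localizing at the even curves and replacing $t^2$ by $t$, which halves the degree and allows an induction. Hence the number of curves is even, and cannot be $1$.

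Several ingredients have a history. Laurent polynomials with their rotation action were used as a model of a loop space by Givental \cite{Giv}. Removing trivial factors from an obstruction bundle is the idea behind reduced virtual classes; see Kiem and Li \cite{KL}. The localization step is the standard one for torus actions \cite{Bri}, and the auxiliary polynomial $Q$ below resembles the one in Drinfeld's model of arc spaces \cite{Dri}. There is also an analogy with Seidel's obstructions to dilations on Milnor fibers \cite{Sei}. No result of these papers is used. The proof of Thm \ref{main} needs only intersection theory as in \cite{Ful} and \cite{EG}.

\section{Preliminaries}

We write $\Ztwo$ for the ring of rational numbers with odd denominator.

\begin{nothing*} \label{slice}
Let $D\neq0$ be a locally nilpotent derivation of an affine $\bk$-domain $B$, and let $A=\ker D$. There exist $g\in A\setminus\{0\}$ and $s\in B$ such that $Ds=g$ and $B_g=A_g[s]$ is a polynomial ring over $A_g$ (see \cite[Ch.\ 1]{Fre}). The ring $A_g\cong B_g/(s)$ is affine. After multiplying $g$ and $s$ by an element of $A$, we may assume that it is regular. For $h\in B\setminus\{0\}$, we write $\deg_Dh$ for the degree of $h$ as a polynomial in $s$.

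Conversely, an affine variety that has a basic cylinder is non-rigid \cite[1.1]{Dai}.
\end{nothing*}

\begin{nothing*} \label{chow}
Let $T=\Gm$. We write $\CH^T_*(Y)$ for the equivariant Chow groups of a $T$-scheme $Y$ \cite{EG}, graded by dimension. They are modules over $\Integ[z]$, where $z$ lowers dimension by $1$. A function $h$ has \emph{weight} $j$ if $h(\lambda\cdot y)=\lambda^jh(y)$. We normalize $z$ so that, for a nonzero regular function $h$ of weight $j$ on a $T$-variety $Y$,
\begin{equation} \label{div}
[\operatorname{div}h]=jz\,[Y].
\end{equation}
The top Chern class of an equivariant bundle $E$ is denoted $\eu(E)$. For a representation with weights $j_1,\dots,j_r$, it equals $j_1\cdots j_r\,z^r$.

Let $L\subseteq W$ be smooth $T$-schemes, with $L$ locally closed in $W$, and let $Y\subseteq W$ be closed and $T$-stable. The refined Gysin map is a $\Integ[z]$-linear map
$$
\CH^T_*(Y)\to\CH^T_*(Y\cap L),\qquad \alpha\mapsto\alpha\cdot_WL .
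$$
It only depends on a neighborhood of $Y\cap L$. So we also use this notation when $Y$, $L$ and $W$ lie in a common ambient space and the hypotheses hold near $Y\cap L$. The following facts from \cite{Ful} hold equivariantly, since they can be applied to the mixed spaces of \cite{EG}. In (a) and (b), $W'\subseteq W$ is smooth, closed, $T$-stable and contains $Y$.
\begin{enumerate}
\item If the scheme $L'=L\cap W'$ is smooth, then
$$\alpha\cdot_WL=\eu(\Nscr_{L/W}/\Nscr_{L'/W'})\cap(\alpha\cdot_{W'}L'),$$
where $\Nscr$ denotes normal bundles \cite[Thm 6.3]{Ful}.
\item If $W'$ is a divisor whose restriction to $L$ is $2L'$, with $L'$ a smooth divisor of $L$, then $\alpha\cdot_WL=2\,(\alpha\cdot_{W'}L')$ \cite[Thm 6.2(c), Cor.\ 8.1.1]{Ful}.
\item If $Y$ is a variety and $Y\cap L$ is generically reduced of the expected dimension, then $[Y]\cdot_WL=[Y\cap L]$ \cite[Prop.\ 7.1]{Ful}.
\end{enumerate}
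\end{nothing*}

\begin{nothing*} \label{degree}
Let $H$ be a representation of $T$ of dimension $r$ whose weights are positive. Let $w$ be the product of the weights, and let $H^\circ=H\setminus\{0\}$. Then $\CH^T_*(H)=\Integ[z]$ and $[0]=wz^r$, so
$$
\CH^T_*(H^\circ)=\Integ[z]/(wz^r).
$$
Let $\beta$ be a class of dimension $k$ on a closed $T$-stable subset of $H^\circ$. Its push-forward to $H^\circ$ has the form $nz^{r-k}$, and we define the \emph{degree} of $\beta$ to be $\deg\beta=n/w$. It is well defined in $\Rat$ if $k\ge1$, and in $\Rat/\Integ$ if $k\le0$. We note three properties.
\begin{enumerate}
\item If $k\ge2$ then $\deg(z\beta)=\deg\beta$.
\item An orbit in $H^\circ$ with trivial stabilizer has degree $1$. Indeed, the orbit map extends to a finite map $\nu:\aff^1\to H$ that is birational onto its image, and $z\,\nu_*[\aff^1]=[0]=wz^r$.
\item The class $\beta$ maps to zero in
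$$\CH^T_*(H^\circ)\otimes_{\Integ[z]}\Ztwo[z^{\pm1}]=(\Ztwo/w\Ztwo)[z^{\pm1}]$$
if and only if $\deg\beta$ has odd denominator. In that case we say that $\beta$ is \emph{$2$-integral}.
\end{enumerate}
\end{nothing*}

\section{Spaces of Laurent polynomials} \label{sec:laurent}

\begin{notation} \label{setup}
In this section and the next one, we fix the following data.
\begin{itemize}
\item A variety $X\subseteq\bk^N$ containing $0$, and a column $f=(f_1,\dots,f_c)$ of polynomials of degree at most $\delta$ that vanish on $X$. We assume that
\begin{equation} \label{square}
f_1\equiv y^2\pmod{\mgoth^3},
\end{equation}
where $y$ is one of the coordinates and $\mgoth$ is the ideal of $0$.
\item A \emph{good} point $p\in X$, by which we mean a point where the $c\times N$ Jacobian matrix $df$ has rank $c$.
\end{itemize}
Given $m,M,K,e\in\Nat$ with $M\ge K+\delta m$, let $V$ be the space of pairs $(\gamma,Q)$, where
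$$
\gamma=\sum_{j=-M}^m\gamma_jt^j\quad(\gamma_j\in\bk^N),\qquad Q=1+q_1t+\cdots+q_et^e\quad(q_j\in\bk).
$$
We view $V$ as a vector space with coordinates $\gamma_j,q_j$. The group $T$ acts by the substitution $t\mapsto\lambda t$, so $\gamma_j$ and $q_j$ have weight $j$. We write $\iota$ for the involution $-1\in T$. A point $p'\in\bk^N$ is identified with the pair $(p',1)$.

Let $H\subseteq V$ be the sum of the positive weight spaces, and put $H_{p'}=p'+H$ and $H^\circ_{p'}=p'+H^\circ$. Thus $H_{p'}$ consists of the pairs in which $\gamma$ is a polynomial with $\gamma(0)=p'$. Let $y_1$ be the coefficient of $t$ in $y(\gamma)$, and let $\Lambda=\{y_1=0\}\subseteq H$.

Since $Q(0)=1$, we can expand in $\bk((t))$:
$$
f_i(\gamma)/Q^2=\sum_j\varphi_{i,j}(\gamma,Q)\,t^j .
$$
Each $\varphi_{i,j}$ is a polynomial function of weight $j$ on $V$. Define
$$
\Phi_0=\{\varphi_{i,j}\mid 1\le i\le c,\ -K\le j\le0\},\quad
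\Phi_1=\Phi_0\cup\{\varphi_{1,1}\},\quad \Phi_2=\Phi_1\cup\{\varphi_{1,2}\}.
$$
For $\nu=0,1,2$, let $W_\nu$ be the set of points of $V$ at which the members of $\Phi_\nu$ vanish and have linearly independent differentials. It is smooth, locally closed and $T$-stable.
\end{notation}

The members of $\Phi_0$ vanish on $H_{p'}$ for every $p'\in X$. Moreover, \eqref{square} gives
\begin{equation} \label{onH}
\varphi_{1,1}|_H=0\qquad\text{and}\qquad\varphi_{1,2}|_H=y_1^2 .
\end{equation}

\begin{definition} \label{adm}
A closed $T$-stable subset $Z$ of $V$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\varphi_{i,j}$ vanishes on $Z$ for all $i$ and all $j\ge-K$;
\item[(A2)] for each $(\gamma,Q)\in Z\cap H^\circ$, the matrix $df(\gamma)$ has rank $c$ over $\bk(t)$;
\item[(A3)] $\iota$ has no fixed point in $Z\cap H^\circ_p$.
\end{itemize}
\end{definition}

For the rest of this section, $Z$ is admissible. Since $df_1(0)=0$, condition (A2) implies that $Z\cap H^\circ=\emptyset$ if $m=0$.

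\begin{lemma} \label{smooth}
\leavevmode
\begin{enumerate}
\item If $p'\in X$ is good then $Z\cap H^\circ_{p'}\subseteq W_0$.
\item $Z\cap H^\circ\subseteq\Lambda\cap W_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\gamma,Q)$ be a point of one of the two sets. In both cases $\gamma$ is a polynomial and $df(\gamma)$ has rank $c$ over $\bk(t)$. In case (b), (A1) and \eqref{onH} give $y_1=0$, and then \eqref{square} shows that the row $df_1(\gamma)$ is divisible by $t^2$.

Suppose that $\sum\mu_{i,j}\,d\varphi_{i,j}=0$ at $(\gamma,Q)$, where the sum is over $\Phi_0$ in case (a) and over $\Phi_2$ in case (b). Let $\mu$ be the row with entries $\mu_i=\sum_j\mu_{i,j}t^{-j}$. These entries are polynomials, except that $\mu_1$ may have a pole of order $2$ in case (b). So in both cases $\mu\,df(\gamma)$ is a row of polynomials, of degree at most $K+\delta m\le M$.

Evaluate the relation on the tangent vectors $(t^{-l}v,0)$, with $v\in\bk^N$ and $0\le l\le M$. We find that the coefficients of $1,t,\dots,t^M$ in $\mu\,df(\gamma)/Q^2$ vanish. Hence $\mu\,df(\gamma)\equiv0\pmod{t^{M+1}}$, so $\mu\,df(\gamma)=0$, so $\mu=0$.
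\end{proof}

\begin{definition}
For $\alpha\in\CH^T_*(Z)$, and for $p'\in X$ either good or equal to $0$, define
$$
C_{p'}(\alpha)=\alpha\cdot_{W_0}H^\circ_{p'}\in\CH^T_*(Z\cap H^\circ_{p'}),\qquad
R(\alpha)=\alpha\cdot_{W_2}(\Lambda\setminus\{0\})\in\CH^T_*(Z\cap H^\circ).
$$
These make sense by Lemma \ref{smooth}. For a $T$-stable subvariety $Y\subseteq Z$ we write $C_{p'}(Y)$ and $R(Y)$, and we put
$$
\vd Y=\dim Y-N(M+1)+c(K+1).
$$
Then $C_{p'}(Y)$ has dimension $\vd Y$, and $R(Y)$ has dimension $\vd Y+1$ (if $m=0$, it is zero). Degrees of classes on $H^\circ_{p'}$ are taken after translating to $H^\circ$.
\end{definition}

\begin{lemma} \label{constant}
$\deg C_p(Y)=\deg C_0(Y)$ for every $T$-stable subvariety $Y\subseteq Z$.
\end{lemma}

\begin{proof}
Normalize an irreducible curve of $X$ through $0$ and $p$, and delete finitely many points. This gives a smooth connected curve $S$ and a morphism $\rho:S\to X$ whose image contains $0$ and $p$, and otherwise consists of good points. Embed $H^\circ\times S$ in $V\times S$ by $(v,\sigma)\mapsto(\rho(\sigma)+v,\sigma)$. By Lemma \ref{smooth}, its intersection with $Y\times S$ lies in $W_0\times S$. So we may form
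$$
[Y\times S]\cdot_{W_0\times S}(H^\circ\times S)
$$
and push it forward to $H^\circ\times S$. Since Gysin maps commute with each other and with push-forward, the restriction of this class to the fiber over $\sigma\in S$ is the push-forward of $C_{\rho(\sigma)}(Y)$. Now $\CH^T_*(H^\circ\times S)$ is a quotient of $\CH^T_*(H\times S)=\CH_*(S)[z]$, and $\CH_0(S)$ restricts to zero on each fiber. So the restriction does not depend on $\sigma$.
\end{proof}

\begin{lemma} \label{twice}
For every $\alpha\in\CH^T_*(Z)$,
$$
\alpha\cdot_{W_1}H^\circ=2R(\alpha)\qquad\text{and}\qquad C_0(\alpha)=2z\,R(\alpha).
$$
\end{lemma}

\begin{proof}
We may assume that $m\ge1$, since otherwise $Z\cap H^\circ=\emptyset$. Near $Z\cap H^\circ$ we have $Z\subseteq W_2\subset W_1\subset W_0$, each $W_\nu$ being a smooth divisor in the next larger one, and $H\subseteq W_1$. By \eqref{onH}, the divisor $W_2$ of $W_1$ restricts to $2\Lambda$ on $H$. So the first equality is \ref{chow}(b). The normal bundle of $W_1$ in $W_0$ is the character of weight $1$, so $C_0(\alpha)=z\,(\alpha\cdot_{W_1}H^\circ)$ by \ref{chow}(a).
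\end{proof}

\section{A parity theorem}

We keep the notation of Section \ref{sec:laurent}.

\begin{proposition} \label{integral}
If $Z$ is admissible, then $R(Y)$ is $2$-integral for every $T$-stable subvariety $Y\subseteq Z$.
\end{proposition}

\begin{proof}
We argue by induction on $m$, for all $M,K,e$ and $Z$ at once. If $m=0$ then $R(Y)=0$. Assume that $m\ge1$.

\smallskip
\noindent{\it Step 1. We may assume that $Y$ lies in the fixed locus $Z^\iota$.}
If it does not, then some coordinate of odd weight $j$ is not identically zero on $Y$. By \eqref{div}, $jz[Y]$ is a sum of classes of $T$-stable subvarieties of smaller dimension. The map $R$ is $\Integ[z]$-linear and $jz$ is a unit of $\Ztwo[z^{\pm1}]$. So the reduction follows from \ref{degree}(c), by induction on $\dim Y$.

\smallskip
\noindent{\it Step 2. The fixed locus.}
The space $V'=V^\iota$ consists of the pairs that are functions of $t'=t^2$. In terms of $t'$, it is the space of Notation \ref{setup} attached to
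$$
m'=\lfloor m/2\rfloor,\quad M'=\lfloor M/2\rfloor,\quad K'=\lfloor K/2\rfloor,\quad e'=\lfloor e/2\rfloor ,
$$
and these numbers satisfy $M'\ge K'+\delta m'$. We mark with a prime all objects attached to $V'$. In particular, $T'=T/\langle\iota\rangle$ acts on $V'$, and $z'$ pulls back to $2z$.

On $V'$ we have $\varphi_{i,2j}=\varphi'_{i,j}$, and $\varphi_{i,j}=0$ for odd $j$. It follows that $Z^\iota$ is admissible in $V'$. In fact (A3) gives the stronger statement
\begin{equation} \label{empty}
Z^\iota\cap H'^{\,\circ}_p=\emptyset .
\end{equation}
The members of $\Phi_2$ of even weight restrict to the members of $\Phi'_1$. At a point of $V'$, their differentials vanish on the odd weight spaces. Hence $W_2\cap V'$ is an open subscheme of $W_1'$. Also, $\Lambda\cap V'=H'$.

\smallskip
\noindent{\it Step 3. Comparison of $R(Y)$ and $R'(Y)$ for $Y\subseteq Z^\iota$.}
Let $F$ be the representation with one basis vector of weight $j$ for each $\varphi_{i,j}\in\Phi_2$. On $\Lambda\cap W_2$, the differentials of these functions give an exact sequence
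$$
0\to\Nscr_{\Lambda/W_2}\to V/\Lambda\to F\to0 .
$$
Over $H'\cap W_2$, it splits into an even and an odd part under $\iota$. The even part of $\Nscr_{\Lambda/W_2}$ is $\Nscr_{H'/W'_1}$. Its odd part $\Nscr^{\rm odd}$ satisfies
$$
\eu(F^{\rm odd})\,\eu(\Nscr^{\rm odd})=\eu\big((V/\Lambda)^{\rm odd}\big).
$$
Apply \ref{chow}(a), and then Lemma \ref{twice} in $V'$. We obtain
$$
R(Y)=\eu(\Nscr^{\rm odd})\cap\big([Y]\cdot_{W_1'}H'^{\,\circ}\big)=\eu(\Nscr^{\rm odd})\cap2R'(Y)_T ,
$$
where $R'(Y)_T$ is the $T$-equivariant class induced by $R'(Y)$. The Euler class of a representation with odd weights is a unit of $\Ztwo[z^{\pm1}]$. So it suffices to show that $2R'(Y)_T$ is $2$-integral.

Let $r,w$ and $r',w'$ be as in \ref{degree}, for the $T$-module $H$ and the $T'$-module $H'$ respectively. Let $k$ be the dimension of $R'(Y)$, and let $nz'^{\,r'-k}$ be its push-forward to $H'^{\,\circ}$. The $T$-equivariant class of $H'$ in $H$ is $(w/2^{r'}w')z^{r-r'}$. So the push-forward of $R'(Y)_T$ to $H^\circ$ is $2^{-k}n(w/w')z^{r-k}$, and
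\begin{equation} \label{scale}
\deg\big(2R'(Y)_T\big)=2^{1-k}\,n/w' .
\end{equation}

\smallskip
\noindent{\it Step 4.}
Suppose that $k\le1$. The induction hypothesis gives $n/w'\in\Ztwo$, so \eqref{scale} belongs to $\Ztwo$.

Suppose that $k\ge2$. Then $C'_0(Y)=2z'R'(Y)$ has positive dimension, so its degree is the rational number $2n/w'$. By Lemma \ref{constant} this equals $\deg C'_p(Y)$, which is $0$ by \eqref{empty}. So \eqref{scale} is zero.
\end{proof}

\begin{theorem} \label{parity}
Let $Z$ be admissible and let $Y\subseteq Z$ be a $T$-stable subvariety with $\vd Y=1$. Then $\deg C_p(Y)\in2\Ztwo$.
\end{theorem}

\begin{proof}
The class $R(Y)$ has dimension $2$. So Lemmas \ref{constant} and \ref{twice}, together with \ref{degree}(a), give $\deg C_p(Y)=2\deg R(Y)$. Now apply Prop.\ \ref{integral}.
\end{proof}

\section{From derivations to cycles}

In this section we prove Thm \ref{main}, by using a locally nilpotent derivation to construct a subvariety $Y$ with $\deg C_p(Y)=1$. If $X$ is a global complete intersection, one can take $e=0$ and forget $Q$. In general, the local equations of $X$ at $P$ also vanish on other components, and the roots of $Q$ record where an orbit meets them.

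Let $X=\Spec B\subseteq\bk^N$ be a variety of codimension $c$ with ideal $I$. Given $f=(f_1,\dots,f_c)$ in $I$, let $\agoth\subseteq B$ be the $0$-th Fitting ideal of $I/(I^2+(f))$. Its zeros are the points of $X$ at which $f$ fails to generate $I$. Near a smooth point of $X$, choose local generators $h=(h_1,\dots,h_c)$ of $I$ and write
\begin{equation} \label{theta}
f=\Theta h ,
\end{equation}
with $\Theta$ a square matrix of regular functions. Then $\agoth$ is locally generated by $\det\Theta$.

\begin{lemma} \label{equations}
Let $P$ be a thick point of an affine variety $X$. One can choose a closed embedding $X\subseteq\bk^N$ with $P=0$, and $f$ as above, such that:
\begin{enumerate}
\item $f$ generates $I$ at $0$;
\item \eqref{square} holds;
\item the subscheme of the smooth locus $X_{\rm reg}$ defined by $\agoth$ is reduced.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any closed embedding with $P=0$. In suitable formal coordinates at $0$, the completion $\widehat I$ is generated by the series $F_i$ of Def.\ \ref{thick} together with the remaining $N-n$ coordinates. Approximate these generators modulo $\mgoth^2\widehat I$ by elements of $I$. This gives $f$ satisfying (a), with $f_1\equiv\ell^2\pmod{\mgoth^3}$ for a linear form $\ell$. If $\ell\neq0$, a linear change of coordinates gives (b). If $\ell=0$, add a new coordinate $y$ that vanishes on $X$, and replace $f$ by $(f_1+y^2,f_2,\dots,f_c,y)$.

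Let $U$ be a finite-dimensional vector space that generates the ideal $\mgoth^2I$. Adding an element of $U^c$ to $f$ preserves (a) and (b). Since $0\notin X_{\rm reg}$, the space $U$ generates the conormal bundle $I/I^2$ on $X_{\rm reg}$. So the map from $X_{\rm reg}\times U^c$ to the total space of $\Hom(\Oscr^c,I/I^2)$ given by the modified $f$ is smooth. The inverse image of the determinantal divisor is therefore reduced. As the characteristic is $0$, its general fiber over $U^c$ is reduced, which is (c).
\end{proof}

\begin{notation} \label{choices}
Until the end of the section, $X=\Spec B$ has a thick point $P=0$, the equations $f$ are as in Lemma \ref{equations}, and $D$ is a nonzero locally nilpotent derivation of $B$. Let $A,g,s$ be as in \ref{slice}, and let $\Omega=\Spec A_g$. Then $X_g=\Omega\times\aff^1$ is smooth. Choose:
\begin{itemize}
\item elements $a_1,a_2,\dots$ of $A$, finite in number and including $g$, that generate $A_g$ together with $1/g$;
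\item finitely many nonzero generators $b_1,b_2,\dots$ of $\agoth$;
\item a $c\times c$ minor $\beta$ of $df$ that is nonzero in $B$, and an $N\times c$ polynomial matrix $G$ with $df\cdot G=\beta\,\mathrm{Id}$.
\end{itemize}
We represent $s$, the $a_j$ and the $b_l$ by polynomials on $\bk^N$. Let $\delta$ bound the degrees of these polynomials, of the $f_i$ and of the entries of $G$. Let $m\ge1$ bound $\deg_D$ of the nonzero coordinate functions of $X$.

Let $p=(\omega,s(p))$ be a general point of $X_g$, and let $\gamma^*(t)=(\omega,s(p)+t)$ parametrize its orbit. Because $p$ is general:
\begin{itemize}
\item $p$ is not a zero of $\agoth$, and so $p$ is good;
\item $\deg h(\gamma^*)=\deg_Dh$ for $h=\beta$ and for each $h=b_l$;
\item the ideal of $\bk[t]$ generated by the $b_l(\gamma^*)$ is reduced, by Lemma \ref{equations}(c).
\end{itemize}
This ideal is generated by $Q^*=\prod_{i=1}^e(1-t/t_i)$, where $e\ge0$ and the $t_i\in\bk^*$ are distinct. Put
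$$
\kappa=3\delta m,\qquad K=\kappa+2e,\qquad M=K+\delta m ,
$$
and let $V$ be as in Notation \ref{setup}. Let $Z\subseteq V$ be the closed $T$-stable subscheme defined by the vanishing of the following coefficients of series in $\bk((t))$:
\begin{itemize}
\item[(Z1)] those of $t^j$ in $f(\gamma)/Q^2$, for $j\ge-K$;
\item[(Z2)] those of $t^j$ in each $a_i(\gamma)$ for $j>0$, and in $s(\gamma)$ for $j>1$;
\item[(Z3)] those of $t^j$ in each $b_l(\gamma)/Q$, for $j>\deg_Db_l-e$.
\end{itemize}
The pair $(\gamma^*,Q^*)$ belongs to $Z$.

Finally, let $d=\dim X$. A basis of the tangent space of $\Omega$ at $\omega$, followed by $\partial/\partial s$, gives a frame $v_1,\dots,v_d\in\bk[t]^N$ of the tangent bundle of $X$ along $\gamma^*$. Since $p$ is good, it is a basis of the kernel of $df(\gamma^*)$ over $\bk(t)$.
\end{notation}

\begin{lemma} \label{unique}
The set $Z\cap H_p^\circ$ is the $T$-orbit of $(\gamma^*,Q^*)$, and this point has trivial stabilizer. The scheme $Z\cap H_p^\circ$ is reduced.
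\end{lemma}

\begin{proof}
Let $(\gamma,Q)\in Z\cap H_p$. By (Z1) we have $f(\gamma)=0$. Since $f$ defines $X$ near $p$, the curve $\gamma$ lies in $X$. By (Z2), the $a_i(\gamma)$ are constant and $s(\gamma)$ has degree at most $1$. So $\gamma(t)=\gamma^*(\lambda t)$ for some $\lambda\in\bk$. By (Z3), $Q$ divides every $b_l(\gamma)$ in $\bk[t]$.

If $\lambda=0$, this forces $Q=1$, so $(\gamma,Q)$ is the point $p$. If $\lambda\ne0$, then $Q$ divides $Q^*(\lambda t)$. Moreover $\deg b_l(\gamma)=\deg_Db_l$, so (Z3) gives $\deg Q\ge e$. Thus $Q=Q^*(\lambda t)$. The stabilizer is trivial because $s(\gamma^*)=s(p)+t$.

It remains to show that the tangent space of $Z\cap H_p$ at $(\gamma^*,Q^*)$ has dimension at most $1$. Let $(\xi,q)$ be a tangent vector, so $\xi\in t\,\bk[t]^N$, $q\in t\,\bk[t]$ and $\deg q\le e$. Linearizing (Z1) gives $df(\gamma^*)\xi=0$, so $\xi$ is a $\bk(t)$-combination of the $v_i$. Linearizing (Z2) gives $da_i(\xi)=0$ for all $i$, and $ds(\xi)\in\bk t$. Hence $\xi\in\bk\,tv_d$. If $\xi=0$, then linearizing (Z3) shows that $b_l(\gamma^*)q/(Q^*)^2$ is a polynomial for every $l$. Then $Q^*$ divides $q$, so $q=0$.
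\end{proof}

\begin{lemma} \label{isadm}
If no nonconstant morphism $\aff^1\to\Sing X$ has $P$ in its image, then $Z$ is admissible.
\end{lemma}

\begin{proof}
Condition (A1) is (Z1), and (A3) follows from Lemma \ref{unique}. To check (A2), let $(\gamma,Q)\in Z\cap H^\circ$. As before, $\gamma$ is a polynomial curve in $X$ with $\gamma(0)=P$, and $Q$ divides every $b_l(\gamma)$. Some $b_l$ is nonzero at $P$. If $\gamma$ were constant we would get $Q=1$, so $(\gamma,Q)$ would be the origin of $H$. Thus $\gamma$ is nonconstant, and so it does not lie in $\Sing X$. It does not lie in the zero set of $\agoth$ either, since it passes through $P$. So its general point is good.
\end{proof}

\begin{lemma} \label{dimension}
Some irreducible component $Y$ of $Z$ through $(\gamma^*,Q^*)$ satisfies $\vd Y\ge1$.
\end{lemma}

\begin{proof}
Put $u=1/t$. We write $\deg$ for the degree in $t$ of an element of $\bk((u))$, and for the largest degree of the entries of a vector.

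\smallskip
\noindent{\it Step 1. A family of Laurent polynomials.}
Let $\alpha$ be a $\bk[[u]]$-point of $\Omega$ and let $\sigma\in t\,\bk[[u]]$. Then $\tilde\gamma=(\alpha,\sigma)$ is a $\bk((u))$-point of $X_g\subset\bk^N$. For every nonzero $h\in B$ we have $\deg h(\tilde\gamma)\le\deg_Dh$; in particular $\deg\tilde\gamma\le m$. We only consider those $\tilde\gamma$ for which $\deg\beta(\tilde\gamma)=\deg_D\beta$. This is an open condition, satisfied by $\gamma^*$. For $\eta\in\bk[[u]]^c$, define
$$
\xi=u^{\kappa+1}\,G(\tilde\gamma)\,\eta/\beta(\tilde\gamma).
$$
Then $df(\tilde\gamma)\xi=u^{\kappa+1}\eta$ and $\deg\xi\le\delta m-\kappa-1=-2\delta m-1$. Let $\gamma$ be obtained from $\tilde\gamma+\xi$ by deleting the terms $t^j$ with $j<-M$. We claim that
\begin{equation} \label{bounds}
\deg f(\gamma)\le-\kappa-1,\quad\deg a_i(\gamma)\le0,\quad\deg s(\gamma)\le1,\quad\deg b_l(\gamma)\le\deg_Db_l .
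\end{equation}
Indeed, let $h$ be a polynomial of degree at most $\delta$. Adding $\xi$ changes $h(\tilde\gamma)$ by terms of negative degree, and the truncation changes it by terms of degree at most $\delta m-M-1\le-\kappa-1$. This gives the last three inequalities. For the first one, note also that $f(\tilde\gamma)=0$ and that $f(\tilde\gamma+\xi)-df(\tilde\gamma)\xi$ has degree at most $2\deg\xi+\delta m\le-\kappa-1$.

The Laurent polynomial $\gamma$ depends only on a finite jet of $(\alpha,\sigma,\eta)$. These jets range over a smooth irreducible variety, because $\Omega$ is smooth. Let $Y_1$ be the closure of the set of all such $\gamma$. It is irreducible, it contains $\gamma^*$, and \eqref{bounds} holds on it.

\smallskip
\noindent{\it Step 2. We have $\dim Y_1\ge N(M+1)-c(\kappa+1)-e+1$.}
We bound from below the rank of the differential of the above parametrization at $\tilde\gamma=\gamma^*$, $\eta=0$. Its image is the truncation of
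$$
\Lscr=\Tscr+u^{\kappa+1}(G/\beta)(\gamma^*)\,\bk[[u]]^c,\qquad\text{where }\ \Tscr=\sum_{i<d}\bk[[u]]\,v_i+\bk[[u]]\,tv_d .
$$
Write $J=df(\gamma^*)$. The map $J:\bk((u))^N\to\bk((u))^c$ is surjective. Its kernel is spanned by the $v_i$, and is contained in $\Tscr+t\,\bk[t]^N$ because $\bk((u))=\bk[[u]]+t\,\bk[t]$. Therefore
$$
\bk((u))^N/(\Lscr+t\,\bk[t]^N)\ \cong\ \bk((u))^c/\big(u^{\kappa+1}\bk[[u]]^c+t\,J\,\bk[t]^N\big).
$$
By \eqref{theta}, the $c\times c$ minors of $J$ generate the ideal $(Q^*)$. So $J\,\bk[t]^N$ has colength $e$ in $\bk[t]^c$, and the quotient above has dimension $c(\kappa+1)+e$.

Now project the image of the differential to the $N(M+1)$ coordinates $\gamma_{-M},\dots,\gamma_0$. By what precedes, the cokernel has dimension at most $c(\kappa+1)+e$. The kernel contains the nonzero vector $tv_d$. This proves the bound.

\smallskip
\noindent{\it Step 3. The roots of $Q$.}
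We work in $Y_1\times(\bk^*)^e$, with coordinates $(\gamma,\tau_1,\dots,\tau_e)$, near the point $(\gamma^*,t_1,\dots,t_e)$. In particular, the $\tau_i$ are distinct. Fix $i$, and write $f=\Theta h$ near $\gamma^*(t_i)$ as in \eqref{theta}. The function $\det\Theta(\gamma^*)$ has a simple zero at $t_i$. So we can choose $c-1$ rows of $\Theta$ that are linearly independent near $\gamma^*(t_i)$. Impose the following $2c$ equations:
\begin{itemize}
\item $h(\gamma(\tau_i))=0$ and $\det\Theta(\gamma(\tau_i))=0$;
\item the $c-1$ chosen rows of $\Theta(\gamma(\tau_i))$ annihilate the derivative $(h\circ\gamma)'(\tau_i)$.
\end{itemize}
They hold at $(\gamma^*,t_1,\dots,t_e)$. Where they hold, the remaining row of $\Theta(\gamma(\tau_i))$ depends on the chosen ones, so it annihilates $(h\circ\gamma)'(\tau_i)$ as well. Hence $f(\gamma)$ vanishes to order at least $2$ at $\tau_i$. Moreover $\gamma(\tau_i)$ is a zero of $\agoth$ on $X$, so every $b_l(\gamma)$ vanishes at $\tau_i$.

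Imposing these equations for all $i$, we obtain an irreducible subvariety through $(\gamma^*,t_1,\dots,t_e)$ of dimension at least
$$
\dim Y_1+e-2ce\ \ge\ N(M+1)-c(K+1)+1 .
$$
Map it to $V$ by setting $Q=\prod_i(1-t/\tau_i)$. This map has finite fibers. On its image, $f(\gamma)/Q^2$ and the $b_l(\gamma)/Q$ are Laurent polynomials. By \eqref{bounds}, their degrees are at most $-\kappa-1-2e=-K-1$ and $\deg_Db_l-e$ respectively, and (Z2) holds. So the image lies in $Z$, and it contains $(\gamma^*,Q^*)$.
\end{proof}

\begin{proof}[Proof of Thm \ref{main}]
Suppose that no nonconstant morphism $\aff^1\to\Sing X$ has $P$ in its image. Then $Z$ is admissible by Lemma \ref{isadm}. Let $Y$ be as in Lemma \ref{dimension}. It is $T$-stable, since $T$ is connected. By Lemma \ref{unique}, the scheme $Y\cap H^\circ_p$ is one reduced orbit with trivial stabilizer. This intersection takes place in the smooth scheme $W_0$, so its dimension is at least $\vd Y$. Hence $\vd Y=1$. By \ref{chow}(c) and \ref{degree}(b), we get $\deg C_p(Y)=1$. This contradicts Thm \ref{parity}.
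\end{proof}

\section{Isolated hypersurface singularities}

\begin{theorem} \label{classif}
Let $n\ge3$, and let $F\in\bk[[x_1,\dots,x_n]]$ be a series of order at least $2$ such that $\Oscr=\bk[[x_1,\dots,x_n]]/(F)$ is an isolated singularity. The following are equivalent:
\begin{enumerate}
\item $\Oscr$ is the completed local ring of a point of some non-rigid affine variety;
\item the quadratic part of $F$ has rank at least $2$;
\item $\Oscr\cong\bk[[u,v,z_1,\dots,z_{n-2}]]/(uv-g)$ for some nonzero $g\in\bk[z_1,\dots,z_{n-2}]$.
\end{enumerate}
\end{theorem}

\begin{proof}
That (a) implies (b) is Thm \ref{main}. Assume (b). The splitting lemma brings $F$ to the form $uv-g$, with $g$ a power series in the other variables. This series has an isolated critical point, so by finite determinacy we may take it to be a polynomial. This gives (c). Assume (c). The hypersurface $uv=g$ is irreducible, and
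$$
u\,\frac{\partial}{\partial z_1}+\frac{\partial g}{\partial z_1}\,\frac{\partial}{\partial v}
$$
is a nonzero locally nilpotent derivation of its coordinate ring. So (a) holds.
\end{proof}

\begin{remark}
For complete intersection singularities with $c\ge2$ equations, Thm \ref{main} gives a necessary condition: every nontrivial linear combination of the $c$ equations has quadratic part of rank at least $2$. We do not determine which of these singularities actually occur.
\end{remark}

\begin{corollary} \label{kernel}
Let $n\ge3$, and suppose that $F\in\bk[x_1,\dots,x_n]$ has an isolated critical point at which its Hessian has rank at most $1$. If $D$ is a locally nilpotent derivation of $\bk[x_1,\dots,x_n]$ with $DF=0$, then $D=0$.
\end{corollary}

\begin{proof}
We may assume that $F$ vanishes at the critical point $P$. The hypersurface $F=0$ is normal at $P$, so $F=F'F''$ with $F'$ irreducible and $F''(P)\ne0$. Suppose that $D\neq0$. As $\ker D$ is factorially closed, $DF'=0$. Dividing $D$ by the largest possible power of $F'$, we obtain a locally nilpotent derivation that induces a nonzero one on $\bk[x_1,\dots,x_n]/(F')$. This contradicts Thm \ref{main}.
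\end{proof}

The next result uses Thm \ref{main} at a non-isolated singular point.

\begin{corollary} \label{nocyl}
Let $X$ be a locally factorial affine variety with an isolated singular point $P$ that is thick. Then $X$ contains no cylinder.
\end{corollary}

\begin{proof}
If $X$ contains a cylinder, then it contains an affine one, say $U$. The complement of $U$ is a union of prime divisors $E_1,\dots,E_r$, and these are Cartier. Let $\tilde X\to X$ be the fiber product of the $\Gm$-bundles attached to the $\Oscr_X(E_i)$. It is an affine variety. The canonical sections of these line bundles become functions on $\tilde X$. The non-vanishing locus of their product is the inverse image of $U$, and is isomorphic to $U\times\Gm^r$. So $\tilde X$ has a basic cylinder, and is non-rigid.

Locally over $X$, the variety $\tilde X$ is a product with $\Gm^r$. So the fiber over $P$ consists of thick points, and it is a connected component of $\Sing\tilde X$. Every morphism from $\aff^1$ to a torus is constant, which contradicts Thm \ref{main}.
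\end{proof}

\section{Pham-Brieskorn rings and projective varieties}

For an $\Nat$-graded domain $B$, we write $B^{(r)}=\bigoplus_iB_{ri}$ for its Veronese subrings. One says that $B$ is \emph{saturated in codimension $1$} if, for each homogeneous prime $\mathfrak p$ of height $1$, the degrees occurring in $B/\mathfrak p$ generate the same group as those occurring in $B$. We use the following result, which builds on \cite{KPZ} and \cite{ChD}.

\begin{nothing}[{\cite[Thm 1.2]{Dai}}] \label{veronese}
Let $B$ be an $\Nat$-graded normal affine $\bk$-domain with $B_0=\bk$ and $\dim B\ge2$, saturated in codimension $1$. If $B$ is rigid, then every $B^{(r)}$ is rigid and $\Proj B$ has no basic cylinder.
\end{nothing}

\begin{corollary} \label{weighted}
Let $n\ge3$. Let $F\in\bk[x_1,\dots,x_n]$ be homogeneous of degree $d$ for positive weights $w_1,\dots,w_n$, and suppose that the origin is an isolated singular point of $F=0$. Then $B=\bk[x_1,\dots,x_n]/(F)$ is non-rigid if and only if $d=w_i+w_j$ for some $i\neq j$.
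\end{corollary}

\begin{proof}
The ring $B$ is a normal domain. If there is no such pair, the quadratic part of $F$ has no mixed term and at most one square. So $B$ is rigid by Thm \ref{main}.

The converse is elementary. Suppose that $d=w_1+w_2$ with $w_1\ge w_2$. If $w_1=w_2$, a linear change of $x_1,x_2$ removes the monomial $x_1^2$ from $F$. In either case we can then write $F=x_1h+h'$, where $x_1$ occurs in neither $h$ nor $h'$. The gradient of $F$ is not zero along the $x_1$-axis, so $F$ contains a monomial $x_1x_l$ with $l\ne1$. By homogeneity, $h$ can replace $x_l$ as a variable, so we may assume that $h=x_l$. For $j\notin\{1,l\}$, the derivation $x_l\,\partial/\partial x_j-(\partial h'/\partial x_j)\,\partial/\partial x_1$ is locally nilpotent, annihilates $F$, and is nonzero on $B$.
\end{proof}

Together with \ref{veronese}, this decides in every dimension whether such a weighted hypersurface has a basic cylinder, provided that $B$ is saturated in codimension $1$. See \cite{DKKW} for earlier results on that problem.

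\begin{corollary} \label{PB}
The statement $\Pscr(n)$ is true for every $n\ge3$, over every field of characteristic $0$.
\end{corollary}

\begin{proof}
Over an algebraically closed field, the origin is an isolated thick point. A nonzero locally nilpotent derivation over any other field extends to the algebraic closure.
\end{proof}

Consequently, the description of the non-rigid Veronese subrings of Pham-Brieskorn rings given in \cite[\S8]{Dai} holds unconditionally. By \cite[\S10]{Dai}, the smooth hypersurfaces $x_1^{a_1}+\cdots+x_n^{a_n}=1$ with the same exponents are rigid as well.

\begin{corollary} \label{projective}
Let $Y\subset\proj^n$ be a smooth complete intersection of positive dimension. Suppose that its equations have degrees at least $2$, and that one of them has degree at least $3$. Then the homogeneous coordinate ring $B$ of $Y$ and all its Veronese subrings are rigid. If $\dim Y\ge3$, then $Y$ contains no cylinder.
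\end{corollary}

\begin{proof}
The vertex of $\Spec B$ is an isolated thick point, so $B$ is rigid. The ring $B$ is normal, and it is saturated in codimension $1$ because it is generated in degree $1$. So \ref{veronese} applies. If $\dim Y\ge3$, then the Picard group of $Y$ is generated by $\Oscr_Y(1)$, so every affine open subset of $Y$ is basic. Since every cylinder contains an affine one, $Y$ has no cylinder.
\end{proof}

\end{document}
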